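\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\Nc}{\mathcal N}
\newcommand{\HL}{\mathbf M}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Carleson Along Dilates of the Primes]{A Carleson Theorem Along the Primes with a Supremum over All Dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a band-limited Schwartz function, and form the Hilbert transform along a dilate of the primes, with the dilation chosen separately at each point:
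\[ \mathcal D_\PP f(x):=\sup_{t>0}\sup_N\Big|\sum_{p\in\pm\PP,\ |p|\le N}(f*\phi_t)(x+tp)\frac{\log|p|}{p}\Big|. \]
We prove that $\mathcal D_\PP$ is bounded on $L^r(\RR)$ for $2\le r<\infty$, and that the corresponding maximal average is bounded for every $r>1$. We also show that the ergodic averages of an $L^r$ function, $r>1$, along the times $\lfloor tp\rfloor$ converge for all real $t$ outside a single null set. As a further consequence, the primes give an explicit sparse affine-invariant differentiation basis on the line, of the kind constructed at random by Aversa and Preiss and by {\L}aba and Pramanik.

The proof combines a multi-frequency Carleson inequality, in which a power saving comes from the sum-product phenomenon, with an analysis of approximate subgroups of the affine group. The latter reduces the error terms to the Fourier uniformity of the primes in almost all intervals of length $N^{1/3+\epsilon}$, due to Matom\"aki, Radziwi{\l}{\l}, Shao, Tao, and Ter\"av\"ainen.
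\end{abstract}
\maketitle

\section{Introduction}
Harmonic analysis along the set of primes, $\PP$, goes back to Bourgain \cite{B88} and Wierdl \cite{W}. They obtained the pointwise ergodic theorem at prime times by way of the inequality
\[ \Big\|\sup_N\frac1N\sum_{p\le N}|f(n+p)|\log p\Big\|_{\ell^r(\Z)}\le C_r\|f\|_{\ell^r(\Z)},\qquad 1<r\le\infty. \]
Mirek and Trojan \cite{MT} proved the corresponding bound for the truncated Hilbert transform along the primes. The multiplier of that transform,
\[ m(\xi):=\sum_{p\in\pm\PP}\frac{\log|p|}{p}\,e(p\xi),\qquad e(x):=e^{2\pi ix}, \]
has a jump at every rational with squarefree denominator.

Mirek then asked whether $m$ may be \emph{translated} by an amount depending on the point of evaluation. Cladek, Henriot, Krause, {\L}aba, and Pramanik \cite{CHKLP} showed that it may, for $\frac32<r<4$, if the translations are confined to a pseudo-lacunary set. Following the Wiener--Wintner theorem along the primes \cite{F+}, Fragkos, Krause, Miheisi, and Sun recently removed both restrictions.

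\begin{theorem}[\cite{FKMS}]\label{FK}
The operator $f\mapsto\sup_\lambda|(m(\cdot+\lambda)\hat f)^\vee|$ is bounded on $\ell^r(\Z)$ for $1<r<\infty$.
\end{theorem}

In this paper we treat the other family of affine symmetries of the frequency line, and allow $m$ to be \emph{dilated}. A translation of $m$ only changes the phases attached to the primes, whereas a dilation moves the sparse set on which $f$ is sampled. The problem therefore has two aspects. Dilation drags each non-zero jump of $m$ along the line, so each jump produces a copy of Carleson's operator. At the same time, a supremum over the dilates of a sparse set is the subject of the spherical maximal theorems of Stein \cite{St} and Bourgain \cite{B86}. On the line, a theorem of that type was proved by {\L}aba and Pramanik \cite{LP} for \emph{random} sets.

For a Schwartz function $\phi$ with compactly supported Fourier transform, put $\phi_t:=t^{-1}\phi(\cdot/t)$, and define
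\begin{align*}
\mathcal M_\PP f(x)&:=\sup_{t>0}\sup_N\frac1N\sum_{p\le N}\log p\int_0^1|f(x+t(p+u))|\,du,\\
\mathcal D_\PP f(x)&:=\sup_{t>0}\sup_N\Big|\sum_{p\in\pm\PP,\ |p|\le N}(f*\phi_t)(x+tp)\frac{\log|p|}{p}\Big|.
\end{align*}
Some smoothing is needed, since otherwise $x+2t$ could be placed at any given point. Our main result is as follows.

\begin{theorem}\label{Main}
The operator $\mathcal M_\PP$ is bounded on $L^r(\RR)$ for $1<r\le\infty$. There is an absolute $r_0<2$ such that $\mathcal D_\PP$ is bounded on $L^r(\RR)$ for $r_0<r<\infty$.
\end{theorem}

Given $f:\Z\to\mathbb C$ and $B\ge1$, apply the first assertion to $x\mapsto\max_{|n-x|\le B+2}|f(n)|$ and to its reflection. This gives the discrete inequality
\begin{equation}\label{disc}
\Big\|\sup_{1/B\le|t|\le B}\sup_N\frac1N\sum_{p\le N}|f(n+\lfloor tp\rfloor)|\log p\Big\|_{\ell^r(\Z)}\le C_{r,B}\|f\|_{\ell^r(\Z)},\qquad r>1.
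\end{equation}
For one value of $t$, convergence of ergodic averages along $\lfloor tp\rfloor$ follows from the Bourgain--Wierdl theorem by passing to a suspension flow. We show that the exceptional set can be chosen independently of $t$.

\begin{theorem}\label{Erg}
Let $T$ be an invertible measure-preserving transformation of a probability space $(Y,\nu)$, and let $f\in L^r(Y)$, $r>1$. Then for almost every $y$ the limit
\[ \lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}f(T^{\lfloor tp\rfloor}y) \]
exists for every $t\in\RR$. If $T$ is weakly mixing, then for almost every $y$ it equals $\int f\,d\nu$ for every $t\ne0$.
\end{theorem}

This fails for $r=1$, already when $t=1$ \cite{LaV}.

Aversa and Preiss found sparse sets whose dilates satisfy the density theorem, and {\L}aba and Pramanik found sparse sets whose dilates differentiate $L^r$ for all $r>1$; see \cite{LP} for both results. Both constructions are probabilistic, and the introduction of \cite{LP} records the problem of giving an explicit example, even for the density theorem. (For lacunary dilates of deterministic Cantor sets, see \cite{BIK}.) The primes provide such an example.

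\begin{corollary}\label{Diff}
For $k\ge1$ let $S_k:=4^{-k}\bigcup_{2^k<p<2^{k+1}}[p,p+1]$. Then $0$ is a density point of the complement of $\bigcup_kS_k$, and for every $f\in L^r_{\rm loc}(\RR)$, $r>1$,
\[ \lim_{t2^{-k}\to0}\frac1{|tS_k|}\int_{x+tS_k}f=f(x)\qquad\text{for almost every }x, \]
where $t>0$ and $k\ge1$ both vary.
\end{corollary}

Two questions are left open. We do not bound $\mathcal D_\PP$ for $r$ near $1$, and we do not take the suprema of Theorems \ref{FK} and \ref{Main} simultaneously.

We now outline the proof. As in \cite{MT,CHKLP}, the multiplier is approximated by pieces centered at rationals of small denominator. On the $K$ rationals with denominators of a given size, Cauchy--Schwarz loses $K^{1/2}$, which exactly cancels the decay of the coefficients. We improve this to $K^{1/2-c}$ for \emph{any} $K$ frequencies, provided the frequency windows are narrow enough. A set that came close to the trivial bound would be both additively and multiplicatively structured, and the Balog--Wooley decomposition \cite{BW} rules this out. The use of variation norms to bound entropy is due to Bourgain \cite{B89}; it was combined with the variational Carleson theorem \cite{OSTTW} in \cite{CHKLP} and \cite{FKMS}.

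The error in the approximation is the more serious matter. For Theorem \ref{FK} it is controlled by a Gowers $U^3$ norm, because van der Corput's inequality removes a modulation. It does not remove a dilation. We show instead that a large error at scale $N$ produces an approximate subgroup of the affine group, following the strategy of Bourgain and Gamburd \cite{BG}; the link between rich lines and this group is due to Elekes \cite{E}. If nearby lines in the resulting family are always almost parallel, then the error correlates with linear phases on intervals of length $N^{1/3+\epsilon}$, contrary to \cite{MRSTT}. Otherwise, a single transversal crossing generates many translations through commutators, and these are excluded by a minor arc estimate.

The paper is organized as follows:

\S2 fixes notation and states the results that we quote;

\S3 proves the multi-frequency inequality;

\S4 disposes of the error terms; and

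\S5 deduces Theorems \ref{Main} and \ref{Erg} and Corollary \ref{Diff}.

\section{Preliminaries}
\subsection{Notation}
We write $\hat f(\xi)=\int f(x)e(-x\xi)\,dx$ for functions and $\hat a(\xi)=\sum_na(n)e(-n\xi)$ for sequences. The spectrum of $f$ is the support of $\hat f$. The distance from a real number $x$ to $\Z$ is $\|x\|$, and $\Nc(E,\delta)$ is the least number of balls of radius $\delta$ that cover $E$. We let $\F_Q$ be the set of rationals in $[0,1)$ with denominator at most $Q$.

Put $\omega(x):=(1+|x|)^{-2}$, and fix an even Schwartz function $\rho$ with $1_{[-2,2]}\le\hat\rho\le1_{[-3,3]}$. Subscripts on $\phi,\psi,\rho,\omega,\Phi,\Psi$ denote $L^1$-normalized dilation. The Hardy--Littlewood maximal function is $\HL f$, and $\HL_rf:=(\HL|f|^r)^{1/r}$. For a summable sequence $a$, set
\[ \T[a]f(x,t):=\sum_na(n)f(x+tn),\qquad \T^*[a]f(x):=\sup_{t>0}|\T[a](f*\phi_t)(x,t)|. \]

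The letters $c,C$ denote positive constants. Constants implied by $\lesssim$ and $\approx$ may depend on the fixed cutoff functions and exponents.

\subsection{Two Elementary Estimates}
For $1\le h\le N$ we have $\sum_n\omega_N(n)\omega_h(x-n)\lesssim\omega_N(x)$. Hence $\T^*[a]f\lesssim\HL f$ whenever $|a|\le\omega_N$. If $a$ is supported in $|n|\lesssim N$, H\"older's inequality also gives
\begin{equation}\label{holder}
\sup_{t>0}\frac1N\sum_n|a(n)|\,(|f|*\omega_{th})(x+tn)\lesssim\Big(\frac1N\sum_n|a(n)|^{r'}\Big)^{1/r'}\HL_rf(x),\quad r>1.
\end{equation}

Next, define
\[ \|G\|_{(\ell)}^2:=\ell\sum_J\sup_J|G|^2, \]
where $J$ runs over the intervals $[k\ell,(k+1)\ell)$, $k\in\Z$. Suppose that $G=\sup_i|f_i|$ and that every $f_i$ has spectrum in $|\xi|\lesssim1/\ell$. The reproducing formula gives $G\lesssim G*\omega_\ell$, and therefore
\begin{equation}\label{sample}
\|G\|_{(\ell)}\lesssim\|G\|_2.
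\end{equation}

\subsection{Variational Preliminaries}
Let $S_\xi f(x):=\int_{-\infty}^\xi\hat f(\zeta)e(x\zeta)\,d\zeta$, and
\[ \V^\beta f(x):=\sup_{\xi_0<\xi_1<\cdots}\Big(\sum_i|S_{\xi_{i+1}}f(x)-S_{\xi_i}f(x)|^\beta\Big)^{1/\beta}. \]
Note that $\sup_\xi|S_\xi f|\le\V^\beta f$.

\begin{theorem}[Theorem 1.2 of \cite{OSTTW}]\label{var}
If $\beta>2$ and $\beta'<r<\infty$, then $\|\V^\beta f\|_r\lesssim\|f\|_r$.
\end{theorem}

\subsection{Combinatorial Preliminaries}
For finite $\Theta\subset\RR$, let $E_+(\Theta)$ and $E_\times(\Theta)$ count the solutions in $\Theta$ of $\theta_1+\theta_2=\theta_3+\theta_4$ and $\theta_1\theta_2=\theta_3\theta_4$, respectively.

\begin{theorem}[Balog--Wooley \cite{BW}]\label{bw}
There is $c_0>0$ such that every finite $\Theta\subset\RR$ has a partition $\Theta^+\cup\Theta^\times$ with $E_+(\Theta^+)+E_\times(\Theta^\times)\lesssim|\Theta|^{3-c_0}$.
\end{theorem}

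\begin{lemma}[Dudley--Haussler \cite{H} -- Special Case]\label{pack}
Let $n$ points in the plane be given, and let $0<\delta<1$. Every family of half-planes has a subfamily of size $\lesssim\delta^{-C}$ such that each member of the family differs from some member of the subfamily on at most $\delta n$ of the points.
\end{lemma}

The affine group consists of the maps $g(y)=x_g+t_gy$, $t_g>0$, under composition. We call its elements lines, with intercept $x_g$ and slope $t_g$. In the next statement the metric is $|x_g-x_{g'}|+|t_g-t_{g'}|$.

\begin{theorem}[Theorem 6.10 of \cite{T} -- Special Case]\label{bsg}
Let $X$ and $S$ lie in a fixed compact subset of the affine group, let $X$ be $\delta$-separated, $0<\delta<1$, and let $K\ge2$. Suppose that $\Nc(S,\delta)\le K|X|$, and that $g^{-1}g'\in S$ for at least $|X|^2/K$ pairs $(g,g')\in X^2$. Then there is $X'\subset X$ with
\[ |X'|\gtrsim K^{-C}|X|,\qquad \Nc\big((X'^{-1}X')^k,\delta\big)\lesssim_kK^{Ck}|X|\quad(k\ge1). \]
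\end{theorem}

To obtain this form of Tao's Balog--Szemer\'edi--Gowers theorem, apply it to $X^{-1}$ and $X$ inside $GL_2(\RR)$. It gives a bounded $O(K^C)$-approximate group $\mathcal H$ with $\Nc(\mathcal H,\delta)\lesssim K^C|X|$, and a translate $\mathcal Hy$ containing $\gtrsim K^{-C}|X|$ points of $X$. Take $X'=X\cap\mathcal Hy$, so that $(X'^{-1}X')^k\subset y^{-1}\mathcal H^{2k}y$.

\subsection{Primes in Short Intervals}
Let $\Lambda$ be the von Mangoldt function. Given $X\ge3$, let $P$ be the product of the primes below $\exp((\log X)^{1/10})$, and set $\Lambda^\sharp(n):=\frac P{\varphi(P)}1_{(n,P)=1}$.

\begin{theorem}[Theorem 1.1 of \cite{MRSTT} -- Special Case]\label{short}
Let $\epsilon,B>0$ and $X^{1/3+\epsilon}\le H\le X^{1-\epsilon}$. For all $x\in[X,2X]$ outside a set of measure $O_{B,\epsilon}(X\log^{-B}X)$,
\[ \sup_\xi\Big|\sum_{x<n\le x+H}(\Lambda(n)-\Lambda^\sharp(n))e(n\xi)\Big|\lesssim_{B,\epsilon}H\log^{-B}X. \]
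\end{theorem}

\section{A Key Multi-Frequency Inequality}
The separation condition in Bourgain's multi-frequency lemma is replaced here by the following one.

\begin{definition}
Let $0<\gamma\le\frac1{100}$. A finite set $\Theta\subset[1,2]$ is \emph{$\gamma$-rigid} if every number $\theta_1+\theta_2-\theta_3-\theta_4$ or $\theta_1\theta_2-\theta_3\theta_4$, with $\theta_i\in\Theta$, is either zero or at least $\gamma$ in absolute value.
\end{definition}

Every finite subset of $[1,2]$ is $\gamma$-rigid for some $\gamma$, and a $\gamma$-rigid set is $\gamma$-separated.

\begin{proposition}\label{key}
There is an absolute $0<\delta_0<1$ such that, for every $\gamma$-rigid $\Theta$ and all scalars $(c_\theta)$,
\[ \Big\|\sup_{u>0}\ \sup_{|\lambda|,|\lambda'|\le\gamma^2}\Big|\sum_{\theta\in\Theta}c_\theta\big(S_{u(\theta+\lambda)}f-S_{u(\theta+\lambda')}f\big)\Big|\Big\|_2\lesssim\|c\|_{2}^{1-\delta_0}\|c\|_{\infty}^{\delta_0}\|f\|_2. \]
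\end{proposition}

\subsection{The Proof}
It is enough to obtain the constant $K^{(1-\delta_0)/2}$ when $|\Theta|=K$ and $|c_\theta|\le1$. Indeed, $\lesssim v^{-2}\|c\|_2^2$ of the coefficients have size $\approx v$, and we may then sum over dyadic $v\lesssim\|c\|_\infty$. The range $2^i\le u\le2^{i+1}$ only involves frequencies $\approx2^i$, so by orthogonality and scaling we may assume that $1\le u\le2$.

\emph{Freezing the spatial variable.} Put $\Delta:=\gamma^2$, and let $\hat f_k:=\hat f\,1_{[(k-10)\Delta,(k+10)\Delta]}$. Every $u$ is within $\Delta$ of some $u_0\in(1+\Delta\Z)\cap[1,2]$. Set
\[ k=k(u_0,\theta):=\lfloor u_0\theta/\Delta\rfloor. \]
This function is injective in each variable separately. Since $|u(\theta+\lambda)-k\Delta|\le5\Delta$, we may replace $f$ by $f_k$ in the term indexed by $\theta$. So it suffices to bound
\[ G(x):=\sup_{u_0}\ \sup_{|u-u_0|,|\lambda|\le\Delta}\Big|\sum_\theta c_\theta S_{u(\theta+\lambda)}f_k(x)\Big|. \]
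We have $\|G\|_2^2=\int\mathbb E_vG(y+v)^2\,dy$, where $\mathbb E_v$ is the mean over $0\le v\le1/\gamma$. For such $v$,
\[ S_\xi f_k(y+v)=e(vk\Delta)S_\xi f_k(y)+S_\xi h_{k,v}(y),\qquad \|h_{k,v}\|_2\lesssim\gamma\|f_k\|_2, \]
and $e(vk\Delta)=e(vu_0\theta)+O(\gamma)$. By Cauchy--Schwarz in $\theta$ and Theorem \ref{var}, these errors contribute $\lesssim K^{1/2}\gamma\|f\|_2\lesssim\|f\|_2$.

Now fix $y$, and put $V_k:=\V^3f_k(y)$ and $D_\theta:=S_{u(\theta+\lambda)}f_k(y)$, so that $|D_\theta|\le V_k$. Theorem \ref{var} gives $\int\sum_kV_k^2\,dy\lesssim\|f\|_2^2$. We may therefore normalize $\sum_kV_k^2=1$, and our task is to prove
\begin{equation}\label{frozen}
\mathbb E_v\sup_{u_0,u,\lambda}\Big|\sum_{\theta\in\Theta'}c_\theta D_\theta\,e(vu_0\theta)\Big|^2\lesssim K^{1-\delta_0},
\end{equation}
where $\Theta'$ is either of the sets $\Theta^+,\Theta^\times$ from Theorem \ref{bw}.

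\emph{Pruning.} Let $0<\eta<1$, and
\[ \Omega:=\{k:\eta K^{-1/2}\le V_k\le\eta^{-1}K^{-1/2}\},\qquad\text{so that }|\Omega|\le\eta^{-2}K. \]
The terms with $k\notin\Omega$ add up to at most $2\eta K^{1/2}$, and we drop them. Let $\Omega(u_0):=\Omega\cap\{k(u_0,\theta):\theta\in\Theta'\}$, and call $u_0$ \emph{heavy} if $|\Omega(u_0)|\ge\eta^2K$. When $u_0$ is not heavy, the sum is at most $\eta K^{1/2}$. Let $h$ be the number of heavy $u_0$. Since $(\theta,k)$ determines $u_0$, we have $h\eta^2K\le K|\Omega|$, and so
\begin{equation}\label{heavy1}
h\le\eta^{-4}K.
\end{equation}

For $\Theta'=\Theta^\times$ we can do better. A pair of elements of $\Omega(u_0)\cap\Omega(u_1)$ gives $\theta_1,\dots,\theta_4$ with $|u_0\theta_1-u_1\theta_3|\le\Delta$ and $|u_0\theta_2-u_1\theta_4|\le\Delta$. Then $|\theta_1\theta_4-\theta_2\theta_3|\le4\Delta<\gamma$, so $\theta_1\theta_4=\theta_2\theta_3$. For fixed $u_0$ the quadruple determines $u_1$, whence $\sum_{u_1}|\Omega(u_0)\cap\Omega(u_1)|^2\le E_\times(\Theta^\times)$. Two applications of Cauchy--Schwarz give
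\[ \frac{(h\eta^2K)^2}{\eta^{-2}K}\le\sum_{u_0,u_1\text{ heavy}}|\Omega(u_0)\cap\Omega(u_1)|\lesssim h\,(hK^{3-c_0})^{1/2}, \]
that is,
\begin{equation}\label{heavy2}
h\lesssim\eta^{-12}K^{1-c_0}\qquad\text{when }\Theta'=\Theta^\times.
\end{equation}

\emph{Entropy.} Fix a heavy $u_0$. For each remaining $\theta$, the continuous function $\xi\mapsto S_\xi f_k(y)$ has $3$-variation $V_k$. Moving from left to right, place a mark at $\xi$ each time this function has changed by $\eta V_k$ since the previous mark. There are at most $\eta^{-3}$ marks for each $\theta$, and so at most $\eta^{-3}K$ marked points $(\theta,\xi)$ in the plane.

Apply Lemma \ref{pack}, with $\delta=\eta^5$, to the half-planes $\{\xi\le u\theta+u\lambda\}$. We obtain $\lesssim\eta^{-C}$ pairs $(\tilde u,\tilde\lambda)$ such that every $(u,\lambda)$ is separated from one of them by at most $\eta^2K$ marked points. For that pair, $|D_\theta-\tilde D_\theta|\le2\eta V_k$ for all but $\eta^2K$ values of $\theta$, and $|D_\theta-\tilde D_\theta|\le V_k$ always. By Cauchy--Schwarz,
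\[ \sum_\theta|D_\theta-\tilde D_\theta|\lesssim\eta K^{1/2}. \]

\emph{Orthogonality.} Up to an error $O(\eta K^{1/2})$, the supremum in \eqref{frozen} is now taken over $\lesssim\eta^{-C}h$ trigonometric polynomials $\sum_{\Theta'}d_\theta e(vu_0\theta)$, with $\|d\|_2\le1$ and $\|d\|_\infty\le\eta^{-1}K^{-1/2}$. Majorize $1_{[0,1/\gamma]}$ by a non-negative function with integral $\lesssim1/\gamma$ and spectrum in $(-\gamma,\gamma)$. By rigidity, each of these polynomials has second moment $\lesssim1$ and fourth moment $\lesssim\eta^{-4}K^{-2}E_+(\Theta')$.

For $\Theta^\times$ we sum the second moments and use \eqref{heavy2}. For $\Theta^+$ we sum the fourth moments and use \eqref{heavy1}. In both cases the left side of \eqref{frozen} is
\[ \lesssim\eta^2K+\eta^{-C}K^{1-c_0/2}. \]
Taking $\eta$ to be a small negative power of $2K$ proves Proposition \ref{key}. \qed

\subsection{Rational Frequencies}
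Let $\mathcal K_Q$ be the set of Schwartz functions $\kappa$ such that $\hat\kappa$ has total variation at most $1$ and is supported in $|\xi|\le c_\phi Q^{-9}$. Here $c_\phi>0$ is a small constant depending on $\phi$.

\begin{corollary}\label{farey}
Let $P(n)=\sum_{\theta\in\F_Q}c_\theta e(n\theta)$ and $\T_Pf:=\sup_{\kappa\in\mathcal K_Q}\T^*[\kappa P]f$. Then
\begin{align}
\|\T_Pf\|_2&\lesssim\log(2Q)\,\|c\|_2^{1-\delta_0}\|c\|_\infty^{\delta_0}\|f\|_2,\label{f2}\\
\|\T_Pf\|_r&\lesssim\|c\|_{\beta'}\|f\|_r\qquad(\beta>2,\ \beta'<r<\infty).\label{fr}
\end{align}
\end{corollary}

\begin{proof}
Extend $c$ periodically. By Poisson summation the multiplier in question is
\[ \hat\phi(t\xi)\sum_{\theta\in\F_Q+\Z}c_{-\theta}\,\hat\kappa(\theta-t\xi), \]
and only $|\theta|\lesssim1$ contribute. Having restricted $\theta$, we remove the factor $\hat\phi(t\xi)$ at the cost of applying $\HL$. As in Uraltsev's convexity argument in \cite{CHKLP}, $\hat\kappa$ is an integral of indicator functions of subintervals of $[-c_\phi Q^{-9},c_\phi Q^{-9}]$ against a measure of mass at most $1$. This leaves sums of the form in Proposition \ref{key}, with $u=1/t$ and $|\lambda|,|\lambda'|\le c_\phi Q^{-9}$.

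The frequency intervals in such a sum are disjoint, so H\"older's inequality and Theorem \ref{var} give \eqref{fr}. For \eqref{f2}, the term $\theta=0$ is covered by Theorem \ref{var}. The other $\theta$ fall into $O(\log2Q)$ ranges $\pm[2^i,2^{i+1})$ with $Q^{-1}\lesssim2^i\lesssim1$. After rescaling to $[1,2]$, each range is $\gamma$-rigid with $\gamma\approx Q^{-4}$, and $c_\phi Q^{-9}\le2^i\gamma^2$. So Proposition \ref{key} applies to each range.
\end{proof}

\section{Reduction to Rationals of Small Denominator}
Let $\vartheta(n):=1_{\pm\PP}(n)\log|n|$. We use the approximants that appear in \cite{MT,CHKLP,FKMS},
\[ \Lambda_s(n):=\sum_{2^s\le q<2^{s+1}}\frac{\mu(q)}{\varphi(q)}\sum_{\substack{a\bmod q\\(a,q)=1}}e(an/q),\qquad s\ge0. \]
For squarefree $q$ the inner sum has modulus $\varphi((q,n))$. Hence $|\Lambda_s|\le2^s$, and $|\Lambda_s(n)|\lesssim(s+1)\#\{d<2^{s+1}:d\mid n\}$. Expanding the $k$th power gives, for all $N\ge1$,
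\begin{equation}\label{mom}
\frac1N\sum_{1\le|n|\le N}|\Lambda_s(n)|^k\lesssim_k(s+1)^k\sum_{d_1,\dots,d_k<2^{s+1}}\frac1{[d_1,\dots,d_k]}\lesssim_k(s+1)^{C_k}.
\end{equation}
Given $\psi\in C_c^\infty(\RR\setminus\{0\})$ and $\alpha\ge1$, define the error at scale $2^j$, $j\ge1$, by
\[ w_j(n):=\psi(2^{-j}n)\Big(\vartheta(n)-\sum_{2^s\le j^\alpha}\Lambda_s(n)\Big). \]
By \eqref{mom},
\begin{equation}\label{wmom}
2^{-j}\sum_n|w_j(n)|^k\lesssim_kj^k\qquad(k\ge1).
\end{equation}
This section is devoted to the following estimate.

\begin{proposition}\label{error}
Let $A\ge1$. If $\alpha$ is large enough in terms of $A$, then
\[ \|\T^*[2^{-j}w_j]f\|_2\lesssim j^{-A}\|f\|_2. \]
\end{proposition}

By reflection we may assume that $\psi$ is supported in $(0,\infty)$, and by \eqref{holder} that $j$ is large. Write $w=w_j$ and
\[ N:=2^j,\quad Q_0:=j^\alpha,\quad L:=j^{2A+4},\quad Q:=N^{1/100},\quad R:=N^{3/5},\quad \epsilon:=10^{-4}. \]
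Let $H$ be the power of two in $(N^{1/3+\epsilon},2N^{1/3+\epsilon}]$. Let $I_N:=\Z\cap[N/C,CN]$, with $C$ so large that $I_N$ contains every integer within $N/C$ of the support of $w$. We write $a\lessapprox b$ to mean $a\lesssim L^Cb$ with an \emph{absolute} exponent $C$; in particular this exponent does not depend on $\alpha$.

\subsection{Number-Theoretic Estimates}
The local Fourier coefficients of $w$ are measured by
\[ E(n):=\frac1H\sup_\xi\max_{h\le H}\Big|\sum_{0\le m<h}w(n+m)e(m\xi)\Big|. \]
This function is supported in $I_N$.

\begin{lemma}\label{local}
We have $\frac1N\sum_nE(n)^4\lesssim Q_0^{-2}$, and hence $\frac1N\sum_nE(n)^2\lesssim Q_0^{-1}$.
\end{lemma}

\begin{proof}
Since $E\lesssim jQ_0$, it suffices to show that $E(n)\lesssim Q_0^{-1/2}$ for all but $O_B(Nj^{-B})$ values of $n\in[X,2X]$, for every $B$ and every $X\approx N$. Partial summation removes $\psi$. The higher prime powers contribute more than $N^{-1/4}$ to $E(n)$ for only $O(N^{3/4})$ values of $n$. The contribution of $\Lambda-\Lambda^\sharp$ is acceptable by Theorem \ref{short}; to handle the maximum over $h$, apply that theorem to blocks of length $\lfloor H/(jQ_0)\rfloor$.

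It remains to treat $\Lambda^\sharp-\sum_{2^s\le Q_0}\Lambda_s$. The Fourier coefficient of the periodic function $\Lambda^\sharp$ at a reduced fraction $a/q$ is $1_{q\mid P}\,\mu(q)/\varphi(q)$. So the coefficients of the difference vanish for $q\le Q_0$, and all of them are $O(Q_0^{-1/2})$. The fundamental lemma of the sieve \cite[Chapter 6]{IK} provides $\Lambda^+(n)=\sum_{d\mid n,\,d\le Q}\lambda_d$ with
\[ \sum_{n\in I}|\Lambda^+(n)-\Lambda^\sharp(n)|\lesssim Q_0^{-1}|I|+jQ \]
for every interval $I$. Thus we may replace $\Lambda^\sharp$ by $\Lambda^+$, and doing so changes each Fourier coefficient by $O(Q_0^{-1})$. What remains is a trigonometric polynomial with coefficients $O(Q_0^{-1/2})$ and frequencies in the $Q^{-2}$-separated set $\F_Q$. Its sum against $e(n\xi)$ over an interval of length at most $H$ is $\lesssim Q_0^{-1/2}(H+Q^4)\lesssim Q_0^{-1/2}H$.
\end{proof}

On short minor arcs we need a power saving.

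\begin{lemma}\label{minor}
Let $I$ be an interval of length $1/R$ whose distance from $\F_Q+\Z$ is at least $N^{-1/2}$. Then $\int_I|\hat w|^2\lesssim N^{1-1/500}$.
\end{lemma}

\begin{proof}
By Plancherel we may replace $\vartheta$ by $\Lambda$. Apply Vaughan's identity \cite[Chapter 13]{IK} with both parameters equal to $Q^{1/2}$. The Type I terms, as well as the $\Lambda_s$, give smooth sums over progressions of modulus at most $Q$. By Poisson summation these are $O(N^{-10})$ on $I$.

In the Type II term we decompose dyadically and separate the variables in $\psi(ml/N)$ by Mellin inversion. By duality, we are left with $O(j)$ sums
\[ \Sigma=\sum_{M<m\le2M}\ \sum_{l\approx N/M}a_ma'_l\,b(ml),\qquad b(n):=\int_Ih(\xi)e(-n\xi)\,d\xi, \]
where $\|h\|_2=1$ and $|a_m|,|a_l'|\lesssim j$. By symmetry, $Q^{1/2}\lesssim M\lesssim N^{1/2}$.

Fix $\xi_0\in I$. The sequence $l\mapsto b(ml)$ has squared $\ell^2$ norm $1/m$. It is orthogonal to $l\mapsto b(m'l)$ unless $\|(m-m')\xi_0\|\le4M/R$. Cauchy--Schwarz in $l$ therefore gives
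\[ |\Sigma|^2\lesssim j^4\frac NM\,|\mathcal Z|,\qquad \mathcal Z:=\{|k|\le M:\|k\xi_0\|\le4M/R\}. \]
The lemma follows once we show that $|\mathcal Z|\lesssim MQ^{-1/4}$.

This is clear if $\mathcal Z$ is $Q^{1/4}$-separated. Otherwise there is $q\le Q^{1/4}$ for which $\zeta:=\|q\xi_0\|\le8M/R$, and $\zeta\ge qN^{-1/2}$ by hypothesis. Along a residue class modulo $q$, the point $k\xi_0$ moves around the circle in steps of length $\zeta$. Hence
\[ |\mathcal Z|\lesssim q\Big(1+\frac{\zeta M}q\Big)\Big(1+\frac M{R\zeta}\Big)\lesssim q+MN^{-1/10}\lesssim MQ^{-1/4}. \qedhere \]
\end{proof}

\subsection{Reduction to a Family of Lines}
We shall deduce Proposition \ref{error} from the next statement.

\begin{proposition}\label{lines}
Let $\ell$ be a power of two with $1\lesssim\ell\le H$. Let $f$ have spectrum in $2\le\ell|\xi|\le6$, with $\|f\|_2^2=N$, and put
\[ Z(g):=\frac1N\sum_nw(n)f(g(n)). \]
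If $\alpha$ is large in terms of $A$, and $j$ is large, then there is no set $X$ of at least $N/(L\ell)$ lines, with slopes in $[1,2]$ and $\ell$-separated intercepts in $[0,N]$, such that $|Z(g)|\ge1/L$ for all $g\in X$.
\end{proposition}

For such $f$ and $t_g\in[1,2]$, estimates \eqref{sample} and \eqref{wmom} give
\begin{equation}\label{triv}
\sum_n|f(g(n))|^2\lesssim N,\qquad |Z(g)|\lesssim j.
\end{equation}

\begin{proof}[Proof of Proposition \ref{error}, assuming Proposition \ref{lines}]
Let $\Psi:=\rho_{1/2}-\rho$, which has spectrum in $2\le|\xi|\le6$. For $2^k\le t\le2^{k+1}$,
\[ f*\phi_t=\Big(f*\rho_{2^kH}+\sum_{1\lesssim\ell\le H}f*\Psi_{2^k\ell}\Big)*\phi_t, \]
where $\ell$ runs over $O(j)$ powers of two.

For $t\in[1,2]$, averaging over blocks of length $H$ and summing by parts gives
\[ \Big|\sum_nw(n)\rho_H(x+tn)\Big|\lesssim\sum_nE(n)\omega_H(x+tn). \]
By scaling, \eqref{holder}, and Lemma \ref{local}, the first term therefore contributes $\lesssim Q_0^{-1/2}\HL_{4/3}f$, uniformly in $t>0$. This is acceptable.

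For the other terms, convolution with $\phi_t$ is dominated by $\HL$, and $\sum_k\|f*\Psi_{2^k\ell}\|_2^2\lesssim\|f\|_2^2$. By scaling, it is then enough to show that
\[ f\mapsto\sup_{1\le t\le2}|\T[w/N](f*\Psi_\ell)(\cdot,t)| \]
has $L^2$ norm $\lesssim jL^{-1/2}$. The kernels here are $O(N^{-10}\omega_N(x))$ for $|x|\ge CN$, so it suffices to bound the norm from $L^2(\RR)$ to $L^2([0,N])$. With $f$ as in Proposition \ref{lines}, the set of intercepts in $[0,N]$ for which some slope gives $|Z|>1/L$ has measure at most $2N/L$. Together with \eqref{triv}, this gives the required bound.
\end{proof}

For the rest of this section we suppose that a set $X$ as in Proposition \ref{lines} exists, and seek a contradiction. We will use C\'ordoba's argument \cite{C} in the following form.

\begin{lemma}\label{cordoba}
For every non-empty $X'\subset X$,
\begin{equation}\label{pairs}
\sum_{n\in I_N}\#\{(g,g')\in X'\times X':|g(n)-g'(n)|\le\ell\}\lesssim jN|X'|.
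\end{equation}
If $|X'|\gtrapprox N/\ell$, then for any functions $G_n\ge0$,
\begin{equation}\label{cord}
\frac1{N|X'|}\sum_{g\in X'}\sum_{n\in I_N}G_n(g(n))\lessapprox\Big(\frac1{N^2}\sum_{n\in I_N}\|G_n\|_{(\ell)}^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose two lines have intercepts at distance $D\ge2\ell$ and come within $\ell$ of each other at some $n\in I_N$. Their slopes then differ by $\gtrsim D/N$, so this happens for $\lesssim N\ell/D$ values of $n$. Summing over pairs gives \eqref{pairs}. For \eqref{cord}, group the lines by the interval $J$ of length $\ell$ that contains $g(n)$, and apply Cauchy--Schwarz in $(n,J)$.
\end{proof}

\subsection{Cleaning Up the Major Arcs}
For $\theta\in\F_Q$ put
\[ c_\theta(n):=\sum_mw(n-m)\rho_{\sqrt N}(m)e(m\theta),\qquad w':=\sum_{\theta\in\F_Q}c_\theta,\qquad w'':=w-w', \]
and define $Z',Z''$ from $w',w''$ as $Z$ was defined from $w$. The functions $\hat c_\theta$ have disjoint supports. Moreover $|\hat w''|\le|\hat w|$, and $\hat w''$ vanishes within $2N^{-1/2}$ of $\F_Q+\Z$. By Lemma \ref{minor},
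\begin{equation}\label{wminor}
\sup_{|I|=1/R}\int_I|\hat w''|^2\lesssim N^{1-1/500}.
\end{equation}

\begin{lemma}\label{clean}
If $\alpha$ is large, at least half of the lines $g\in X$ satisfy $|Z''(g)|\ge1/(2L)$.
\end{lemma}

\begin{proof}
Write $c(n)=(c_\theta(n))_\theta$. Partial summation on blocks of length $H$ gives $\|c(n)\|_\infty\lesssim\sum_m\omega_{\sqrt N}(m)E(n-m)$. So by Plancherel and Lemma \ref{local},
\begin{equation}\label{cn}
\frac1N\sum_n\|c(n)\|_2^2\lesssim j^2,\qquad\frac1N\sum_n\|c(n)\|_\infty^2\lesssim Q_0^{-1}.
\end{equation}

Let $P_n(m):=\sum_\theta c_\theta(n)e(m\theta)$. We have $\sum_m\rho_H(m)=1$ and
\[ |c_\theta(n+m)-e(m\theta)c_\theta(n)|\lesssim|m|N^{-1/2}jQ_0, \]
while $c_\theta(n)=O(N^{-10}\omega(n/N))$ for $n\notin I_N$. Since $Q^2HN^{-1/2}jQ_0\lesssim N^{-1/10}$, it follows that
\[ w'(m)=\sum_{n\in I_N}(\rho_HP_n)(m-n)+O\big(N^{-1/10}\omega(m/N)\big). \]
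In view of \eqref{triv},
\[ |Z'(g)|\le\frac1N\sum_{n\in I_N}G_n(g(n))+O(N^{-1/10}),\qquad G_n:=\sup_{1\le t\le2}|\T[\rho_HP_n]f(\cdot,t)|. \]

A constant multiple of $\rho_H$ lies in $\mathcal K_Q$. Apply \eqref{f2}, with a cutoff $\phi$ chosen so that $f*\phi_t=f$ for $t\le2$, and then \eqref{sample}. This gives
\[ \|G_n\|_{(\ell)}\lesssim j\,\|c(n)\|_2^{1-\delta_0}\|c(n)\|_\infty^{\delta_0}N^{1/2}. \]
By \eqref{cord}, \eqref{cn}, and H\"older's inequality, the mean of $|Z'|$ over $X$ is $\lessapprox Q_0^{-\delta_0/2}$. For large $\alpha$ this is less than $1/(4L)$, and the lemma follows from Markov's inequality.
\end{proof}

We discard the other lines of $X$.

\subsection{An Approximate Group}
Give the affine group the metric
\[ d(g,g'):=|x_g-x_{g'}|+N|t_g-t_{g'}|. \]
All the lines below have $|x_g|\lesssim N$ and $t_g\approx1$, and multiplication and inversion are uniformly Lipschitz on such lines. Let $\pi(g)F:=t_g^{-1}F\circ g^{-1}$.

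Choose an even Schwartz function $\Phi$ with $\hat\Phi=1$ on $1\le|\xi|\le16$ and with spectrum in $\frac12\le|\xi|\le32$. Put $W:=\sum_nw(n)\Phi_\ell(\cdot-n)$, and let $\widetilde W$ be defined in the same way from $w''$. For $t_g\in[1,2]$,
\begin{equation}\label{coef}
Z(g)=\frac1N\int f\cdot\pi(g)W,\qquad Z''(g)=\frac1N\int f\cdot\pi(g)\widetilde W.
\end{equation}
Both $(1+|n|/N)w(n)$ and $(1+|n|/N)w''(n)$ have $\ell^2$ norm $\lesssim jN^{1/2}$. Hence for $F\in\{W,\widetilde W\}$ we have $\|F\|_2\lesssim jN^{1/2}$, and differentiation in the intercept and slope gives
\begin{equation}\label{lip}
\|\pi(g)F-\pi(g')F\|_2\lesssim jN^{1/2}\,d(g,g')/\ell.
\end{equation}

\begin{lemma}\label{group}
After passing to a subset of $X$, we may assume that $|X|\gtrapprox N/\ell$ and that $\A:=X^{-1}X$ satisfies $\Nc(\A^k,\ell)\lesssim_kL^{Ck}|X|$ for all $k$.
\end{lemma}

\begin{proof}
By \eqref{coef} and Cauchy--Schwarz,
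\[ \sum_{g,g'\in X}|\langle\pi(g)W,\pi(g')W\rangle|\ge N|X|^2L^{-2}. \]
Each term equals $t_g^{-1}|\langle W,\pi(g^{-1}g')W\rangle|$ and is $\lesssim j^2N$. So $\gtrapprox|X|^2$ of the quotients $g^{-1}g'$ lie in
\[ S:=\{a\in X^{-1}X:|\langle W,\pi(a)W\rangle|\ge N/(2L^2)\}. \]
On the other hand, $W$ has spectrum in $|\xi|\approx1/\ell$, so Plancherel gives
\[ \int_{1/4}^4\int_\RR|\langle W,\pi(a)W\rangle|^2\,dx_a\,dt_a=\int_{1/4}^4\int_\RR|\hat W(\xi)\hat W(t\xi)|^2\,d\xi\,dt\lesssim\ell\,\|W\|_2^4\lessapprox\ell N^2. \]
By \eqref{lip}, the integrand on the left is $\gtrapprox N^2$ on the ball of radius $L^{-4}\ell$ about any point of $S$. Such a ball has area $\gtrapprox\ell^2/N$, and so $\Nc(S,\ell)\lessapprox N/\ell$. Now divide the intercepts by $N$, which is an automorphism of the group, and apply Theorem \ref{bsg} with $\delta=\ell/N$.
\end{proof}

\subsection{Finding a Crossing}
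Call $n\in I_N$ \emph{rich} if the set $\{g(n):g\in X\}$ meets at least $L^{-10}|X|$ of the intervals $[k\ell,(k+1)\ell)$. Say that $g,g'$ \emph{cross} at $n$ if
\[ |g(n)-g'(n)|\le H\qquad\text{and}\qquad|t_{g'}/t_g-1|\ge\ell/H. \]

\begin{lemma}\label{cross}
If $\alpha$ is large, then two lines of $X$ cross at some rich $n$.
\end{lemma}

\begin{proof}
Write
\[ Z(g)=\frac1N\sum_{n\in I_N}B_nf(g(n),t_g),\qquad B_nf(y,t):=\frac1H\sum_{0\le m<H}w(n+m)f(y+tm). \]
By Cauchy--Schwarz, an $n$ that is not rich contributes at least $L^{10}|X|$ to the left side of \eqref{pairs}. So there are $\lesssim L^{-9}N$ such $n$. By H\"older's inequality with exponents $4,4,2$, together with \eqref{wmom} and \eqref{triv}, they contribute $\lesssim jL^{-9/4}$ to $Z(g)$. Thus the rich $n$ contribute at least $1/(2L)$ in absolute value, for every $g\in X$.

Suppose that no two lines cross at a rich $n$, and fix a rich $n$. For each interval $I=[kH,(k+1)H)$ there is $t_I\in[1,2]$ such that $|t_g-t_I|\le2\ell/H$ whenever $g(n)\in I$. For $y\in I$ put
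\[ G_n(y):=\sup_{|t-t_I|\le2\ell/H}|B_nf(y,t)|. \]
Taylor expansion of the entire function $f$ gives
\[ G_n(y)\le\sum_{i\ge0}\frac{2^i}{i!}\Big|\frac1H\sum_{0\le m<H}w(n+m)\Big(\frac mH\Big)^i\ell^if^{(i)}(y+t_Im)\Big|. \]
The inner sum is a convolution of $\ell^if^{(i)}$ with a measure supported in $[-2H,2H]$. By partial summation, the Fourier transform of this measure is bounded by $2E(n)$. So the inner sum has $L^2(I)$ norm at most $2E(n)\|\ell^if^{(i)}\|_{L^2(5I)}$, and the analogous bound holds for its derivative in $y$.

We now use the Sobolev inequality $\ell\sup_J|F|^2\lesssim\int_J(|F|^2+\ell^2|F'|^2)$ for $|J|=\ell$, and Bernstein's inequality $\|\ell^if^{(i)}\|_2\le C^i\|f\|_2$. Summing over $I$ and $i$, we obtain $\|G_n\|_{(\ell)}\lesssim E(n)N^{1/2}$.

Finally, \eqref{cord} and Lemma \ref{local} give $1/(2L)\lessapprox Q_0^{-1/2}$, which is false for large $\alpha$.
\end{proof}

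\subsection{From a Crossing to Translations}
Let $\tau_u$ denote the map $y\mapsto y+u$. The next lemma is where we need $H^3$ to be barely larger than $N$.

\begin{lemma}\label{trans}
There are an absolute $k$ and an $\ell$-separated set $U$, contained in an interval of length $R$, such that $\tau_u\in\A^k$ for all $u\in U$ and
\[ |U|\gtrapprox N^{-6\epsilon}R/\ell. \]
\end{lemma}

\begin{proof}
For $U\subset\RR$ and $0<r_1\le r_2$, define the density of $U$ between these two scales by
\[ D(U;r_1,r_2):=\frac{r_1}{r_2}\sup_{|I|=r_2}\Nc(U\cap I,r_1). \]
It is unchanged when $U,r_1,r_2$ are dilated together. It changes by a bounded factor when the points of $U$ move by $O(r_1)$. We also have
\begin{align}
D(U;r_2,r_3)&\gtrsim D(U;r_1,r_4),\label{D1}\\
D(U;r_1,r_3)&\ge(r_2/r_3)\,D(U;r_1,r_2),\label{D2}\\
D(U+U';r_1,r_3)&\gtrsim D(U;r_1,r_2)\,D(U';r_2,r_3)\label{D3}
\end{align}
for $r_1\le r_2\le r_3\le r_4$. Here \eqref{D1} follows by pigeonholing, \eqref{D2} is immediate, and for \eqref{D3} one translates a dense piece of $U$ by a $3r_2$-separated subset of $U'$.

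Let $n$ be the rich point given by Lemma \ref{cross}. For $a\in\A$ write $y_a:=a(n)-n$ and $s_a:=t_a-1$, so that $|s_a|\le1$. If $a=g^{-1}g'$ then $y_a=(g'(n)-g(n))/t_g$. Thus the crossing gives $b\in\A$ with
\[ |y_b|\le H,\qquad\sigma:=|s_b|\ge\ell/H, \]
and richness gives $D(\{y_a:a\in\A\};\ell,N)\gtrapprox1$. Note that $\sigma N\ge R\ge H$. By \eqref{D1}, it is enough to find a set of translations in $\A^k$ with density $\gtrapprox N^{-6\epsilon}$ between the scales $\ell$ and $\sigma N$.

The set $\A$ is symmetric, and the commutator $aba^{-1}b^{-1}\in\A^4$ is the translation by
\begin{equation}\label{comm}
s_ay_b-s_by_a.
\end{equation}
Let $U_0$ be the set of these numbers, for $a\in\A$. Since $|s_ay_b|\le H$, \eqref{D1} gives
\begin{equation}\label{U0}
D(U_0;H,\sigma N)\gtrapprox1.
\end{equation}
It remains to fill in the scales between $\ell$ and $H$.

\emph{Case 1: some $b'\in\A$ has $\ell/H\le\sigma'\le\min(\sigma,N^{-\epsilon})$, where $\sigma':=|s_{b'}|$.} Let $m\ge0$ be the least integer with $(\sigma')^mH\le\ell$; then $m\le1/\epsilon$. The commutator $b'\tau_ub'^{-1}\tau_u^{-1}$ is the translation by $s_{b'}u$. So for an absolute $k$, the set $\A^k$ contains the translations by all elements of
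\[ U_1:=U_0+s_{b'}U_0+\dots+s_{b'}^mU_0. \]
Put $D_0:=D(U_0;H,H/\sigma')$. For $1\le i\le m$, the set $s_{b'}^iU_0$ has density $D_0$ between $(\sigma')^iH$ and $(\sigma')^{i-1}H$. Hence \eqref{D3}, \eqref{U0}, and \eqref{D1} give $D(U_1;\ell,\sigma N)\gtrapprox D_0^m$. Moreover, by \eqref{U0}, \eqref{D1}, and \eqref{D2},
\[ D_0\gtrapprox\min(1,\sigma\sigma'N/H)\ge\min(1,(\sigma')^2N/H). \]
If $(\sigma')^2N\ge H$, then $D_0^m\gtrapprox1$. If not, then $(\sigma')^2H<H^2/N\le\ell$, so that $m\le2$, and $D_0\gtrapprox\ell^2N/H^3\gtrsim N^{-3\epsilon}$. In either case $D_0^m\gtrapprox N^{-6\epsilon}$.

\emph{Case 2: there is no such $b'$.} Since $b$ itself does not qualify, $\sigma>N^{-\epsilon}$. Therefore every $a\in\A$ with $|s_a|\le N^{-\epsilon}$ has $|s_a|<\ell/H$. Pigeonholing the slopes of $X$ into intervals of length $N^{-\epsilon}$ shows that
\[ D(\{y_a:a\in\A,\ |s_a|\le N^{-\epsilon}\};\ell,N)\gtrapprox N^{-\epsilon}. \]
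For these $a$, the first term in \eqref{comm} is at most $\ell$ in absolute value. So $D(U_0;\ell,\sigma N)\gtrapprox N^{-\epsilon}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lines}]
Take $U$ from Lemma \ref{trans}, and fix $g_0\in X$. The $|X||U|$ products $g\tau_{-u}$, with $g\in X$ and $u\in U$, lie in $g_0\A^{k+1}$. By Lemma \ref{group}, this set is covered by $\lessapprox|X|$ balls of radius $L^{-4}\ell$. So there is a line $z$, with slope in $[1,2]$, such that
\[ d(g,z\tau_u)\lesssim L^{-4}\ell \]
for $\gtrapprox|U|$ pairs $(g,u)$. Since $X$ is $\ell$-separated, these pairs have distinct $u$. By Lemma \ref{clean}, \eqref{coef}, and \eqref{lip}, we have $|Z''(z\tau_v)|\ge1/(4L)$ whenever $v$ is within $L^{-4}\ell$ of such a $u$. Hence, for an interval $I_0$ of length $2R$,
\begin{equation}\label{lower}
\int_{I_0}|Z''(z\tau_v)|^2\,dv\gtrapprox\ell|U|\gtrapprox N^{-6\epsilon}R.
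\end{equation}

On the other hand, $Z''(z\tau_v)=\frac1N\int\hat w''(-\xi)\hat F(\xi)e(v\xi)\,d\xi$, where $F:=f\circ z$ satisfies $\|F\|_2^2\le N$. Majorize $1_{I_0}$ by a non-negative function with integral $\lesssim R$ and spectrum in $[-1/R,1/R]$, and let $I$ run over a partition of $\RR$ into intervals of length $1/R$. The left side of \eqref{lower} is then
\[ \lesssim\frac R{N^2}\sum_I\Big(\int_I|\hat w''(-\xi)\hat F(\xi)|\,d\xi\Big)^2\lesssim N^{-1/500}R, \]
by Cauchy--Schwarz and \eqref{wminor}. Since $6\epsilon<1/500$, this contradicts \eqref{lower} for large $j$.
\end{proof}

\section{Completing the Proofs}
\subsection{The Maximal Inequalities}
By \eqref{holder} and \eqref{wmom}, the operator $\T^*[2^{-j}w_j]$ has norm $\lesssim j$ on every $L^r$, $r>1$. Fix $1<r<\infty$. Interpolating with Proposition \ref{error}, we may choose $\alpha$ so that
\begin{equation}\label{errp}
\|\T^*[2^{-j}w_j]f\|_r\lesssim j^{-2}\|f\|_r.
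\end{equation}
Since $\vartheta\psi_{2^j}=2^{-j}w_j+\sum_{2^s\le j^\alpha}\Lambda_s\psi_{2^j}$, it remains to treat each $\Lambda_s$. For a general $\psi\in C_c^\infty(\RR\setminus\{0\})$, set
\[ \mathcal M_sf:=\sup_{j:\,j^\alpha\ge2^s}\T^*[\Lambda_s\psi_{2^j}]f. \]
For the particular choice $\psi(x)=(\zeta(x)-\zeta(2x))/x$, where $\zeta$ is smooth and even with $1_{[-1/2,1/2]}\le\zeta\le1_{[-1,1]}$, set also
\[ \mathcal D_sf:=\sup_J\T^*\Big[\Lambda_s\sum_{2\le j\le J,\ j^\alpha\ge2^s}\psi_{2^j}\Big]f. \]

\begin{lemma}\label{slices}
For each $1<r<\infty$ there is $c_r>0$ with $\|\mathcal M_sf\|_r\lesssim2^{-c_rs}\|f\|_r$. The same holds for $\mathcal D_s$ when $r_0<r<\infty$, for an absolute $r_0<2$.
\end{lemma}

\begin{proof}
Let $h:=3c_\phi^{-1}2^{9(s+1)}$. When $h\le2^j$ we have $|\psi_{2^j}-\psi_{2^j}*\rho_h|\lesssim h2^{-j}\omega_{2^j}$, and only finitely many pairs $(j,s)$ with $j^\alpha\ge2^s$ have $h>2^j$. So replacing each $\psi_{2^j}$ by $\psi_{2^j}*\rho_h$ changes either operator by
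\[ \lesssim\sum_{j^\alpha\ge2^s}2^{10s-j}\,\HL f\lesssim2^{-s}\HL f. \]

The Fourier transform of $\psi_{2^j}$ has total variation $O(1)$. So does that of the sum defining $\mathcal D_s$, which telescopes to a difference of two dilates of $\zeta(x)/x$. After the replacement, the kernels therefore lie in a fixed multiple of $\mathcal K_{2^{s+1}}$, and Corollary \ref{farey} applies with $P=\Lambda_s$.

The function $\Lambda_s$ has at most $2^{2s+2}$ coefficients, each of size $\lesssim(s+1)2^{-s}$. By \eqref{f2}, both operators have $L^2$ norm $\lesssim2^{-\delta_0s/2}$.

By \eqref{holder} and \eqref{mom}, $\mathcal M_s$ has norm $\lesssim(s+1)^{C_r}$ on each $L^r$, $r>1$, and we interpolate. By \eqref{fr}, $\mathcal D_s$ has $L^r$ norm $\lesssim(s+1)2^{(2/\beta'-1)s}$ whenever $1<\beta'<\min(2,r)$. For $r>2$ we take $\beta'$ close to $2$ and interpolate. Interpolating instead with the case $r=\frac32$, $\beta'=\frac43$, gives a range $r_0<r\le2$.
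\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By \eqref{errp} and Lemma \ref{slices}, the operator
\begin{equation}\label{smoothmax}
f\mapsto\sup_j\T^*[\vartheta\psi_{2^j}]f
\end{equation}
is bounded on $L^r$, $1<r<\infty$, for all admissible $\phi$ and $\psi$. Taking $\phi\ge1_{[-1,1]}$ and $\psi\ge1_{[1/2,1]}$ gives the assertion about $\mathcal M_\PP$; the case $r=\infty$ is Chebyshev's bound.

For the odd $\psi$ above, $\sum_{2\le j\le J}\psi_{2^j}(x)=\zeta(2^{-J}x)/x$ when $|x|\ge2$. So \eqref{errp} and Lemma \ref{slices} bound the smoothly truncated version of $\mathcal D_\PP$. The difference between the sharp and smooth truncations is dominated by an operator \eqref{smoothmax} applied to $|f|$, with $\phi$ replaced by a band-limited Schwartz majorant of $|\phi|$. One such majorant is $\sum_k(\sup_{[k-1,k+1]}|\phi|)\,\phi^0(\cdot-k)$, where $\phi^0\ge1_{[-1,1]}$ is a band-limited Schwartz function.
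\end{proof}

\begin{proof}[Proof of Corollary \ref{Diff}]
By Chebyshev's bounds, $S_k$ occupies a proportion $\approx1/k$ of $[2^{-k},2^{1-k}]$, and the mean of $|f|$ over $x+tS_k$ is $\lesssim\mathcal M_\PP f(x)$. The limit formula is clear for continuous $f$. Theorem \ref{Main} extends it to $L^r$ by density, and hence to $L^r_{\rm loc}$.
\end{proof}

\subsection{Pointwise Convergence}
\begin{proof}[Proof of Theorem \ref{Erg}]
By partial summation it suffices to consider
\[ \frac1N\sum_{1\le n\le N}\vartheta(n)F_y(tn),\qquad F_y(x):=f(T^{\lfloor x\rfloor}y), \]
and we may restrict to $1/B\le|t|\le B$ for a fixed integer $B$. Calder\'on's transference principle \cite{Ca} carries \eqref{disc} over to $Y$, so we may assume that $f$ is bounded. In the weakly mixing case we may also assume that $\int f\,d\nu=0$. We treat $t>0$; changing the sign of $t$ amounts to reflecting $\psi$ in what follows.

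Let $\chi$ be a band-limited Schwartz function, and set
\[ G_y:=F_y*\chi=\sum_mf(T^my)\,\tilde\chi(\cdot-m),\qquad\tilde\chi:=\chi*1_{[0,1)}. \]
Choose $\phi$ with $\chi*\phi_t=\chi$ for $t\le B$, and let $\psi\in C_c^\infty(0,\infty)$. The map $a\mapsto\sum_ma(m)\tilde\chi(\cdot-m)$ is bounded from $\ell^2$ to $L^2$, and \eqref{sample} allows us to sample our maximal functions at the integers. Thus \eqref{errp} and Lemma \ref{slices} transfer to $Y$, giving
\begin{align*}
\Big\|\sup_t\Big|\sum_n2^{-j}w_j(n)G_y(tn)\Big|\Big\|_{L^2(Y)}&\lesssim j^{-2}\|f\|_2,\\
\Big\|\sup_t\sup_{j^\alpha\ge2^s}\Big|\sum_n\Lambda_s(n)\psi_{2^j}(n)G_y(tn)\Big|\Big\|_{L^2(Y)}&\lesssim2^{-c_2s}\|f\|_2.
\end{align*}
For almost every $y$, the first supremum tends to zero as $j\to\infty$, and the second is summable in $s$. By dominated convergence in $s$, the convergence of $\sum_n\vartheta(n)\psi_{2^j}(n)G_y(tn)$ reduces to that of
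\[ \sum_ne(n\theta)\psi_{2^j}(n)G_y(tn)=\sum_mf(T^my)\,\psi_{2^j}(m/t)\sum_ne(n\theta)\tilde\chi(tn-m)+O(2^{-j}) \]
for each rational $\theta$. By Poisson summation, the inner sum on the right is a trigonometric polynomial in $m$. The classical Wiener--Wintner theorem now gives convergence for all $t$ and $\theta$, outside one null set. The limit is $\int\psi$ times a quantity that does not depend on $\psi$, and it vanishes in the weakly mixing case.

Apply this to a countable family of $\psi$ approximating the functions $a^{-1}1_{[0,a]}$, $1\le a\le2$. Since $G_y$ is bounded, the prime number theorem shows that, for almost every $y$, the averages $\frac1N\sum_{1\le n\le N}\vartheta(n)G_y(tn)$ converge for all $t$ in our range.

It remains to remove the smoothing. We use the countable family $\chi=\rho_{1/k}(\cdot+b)$, with $k\ge1$ an integer and $b$ rational, for which
\[ |G_y(x)-F_y(x+b)|\lesssim\|f\|_\infty(1+k\|x+b\|)^{-1}. \]
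If $t$ is irrational, take $b=0$; then $tp$ is equidistributed modulo $1$, by Vinogradov's theorem. If $t=a/q$, take $b=1/(2q)$; then $F_y(tn+b)=F_y(tn)$ and $\|tn+b\|\ge1/(2q)$ for every $n$. In both cases
\[ \lim_{k\to\infty}\limsup_{N\to\infty}\frac1N\sum_{1\le n\le N}\vartheta(n)|G_y(tn)-F_y(tn)|=0, \]
and the theorem follows.
\end{proof}

\end{document}
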